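\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\dt{\partial_t}
\def\eps{\varepsilon}
\def\bn{\overline{\nabla}}
\def\ls{\lesssim}
\def\cK{\mathcal{K}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}

\title[Global classical solutions near the Charney flow]{Global classical solutions and inviscid damping for the 3D Quasi-Geostrophic equation near the Charney flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the inviscid three-dimensional quasi-geostrophic equation has global classical solutions near the easterly Charney flow, with an active buoyancy on the ground and no friction. The perturbations are small in a Sobolev space, periodic with respect to a Diophantine lattice, and satisfy a compatibility condition which the flow preserves. The wind and the buoyancy return to equilibrium at optimal rates, and the potential vorticity scatters.
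\end{abstract}

\maketitle

\section{Introduction}

At the scale of weather systems, rotation and stratification keep the wind almost horizontal and almost tangent to the isobars. The quasi-geostrophic equation describes the slow evolution of this balanced state (see Pedlosky \cite{Ped}, and for its derivation Bourgeois and Beale \cite{BB}, and Desjardins and Grenier \cite{DG}). We consider it with constant stratification, and with neither forcing nor friction. Let $z>0$ be the height and $x=(x_1,x_2)$ the horizontal position. We write
$$
\bn=(\partial_1,\partial_2),\qquad \{f,g\}=\bn^\perp f\cdot\bn g=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g .
$$
The stream function $\Psi$ then satisfies
\begin{align}
&(\dt+\bn^\perp\Psi\cdot\bn)(\Delta\Psi+\beta x_2)=0, && z>0,\label{QG1}\\
&(\dt+\bn^\perp\Psi\cdot\bn)\,\partial_z\Psi=0, && z=0,\label{QG2}
\end{align}
where $\Delta$ is the Laplacian in $(z,x)$ and $\beta>0$.

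Two quantities are transported: the potential vorticity $\Delta\Psi+\beta x_2$ in the interior, and the buoyancy $\partial_z\Psi$ on the ground. The second is the delicate one, because it induces a velocity which is no smoother than itself. When it is constant, classical solutions are global \cite{BB}. When it is not, Puel and Vasseur \cite{PV} constructed global weak solutions. Novack and Vasseur \cite{NV} obtained global classical solutions after adding Ekman friction to \eqref{QG2}. We show that the interior of the fluid can do the work of this friction.

The classical steady state with a nontrivial buoyancy on the ground is the vertical shear of Charney \cite{Ch}. A westerly shear is baroclinically unstable \cite{Ch,Bu}. We study the easterly one, $\Psi=zx_2$, which is stable by the criterion of Charney and Stern \cite{CS}. Set
$$
\Psi=zx_2+\psi,\qquad q=\Delta\psi,\qquad \theta=\partial_z\psi|_{z=0}.
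$$
The system becomes
\begin{equation}\label{P}
\begin{aligned}
&\dt q-z\partial_1q+\beta\partial_1\psi+\{\psi,q\}=0, && z>0,\\
&\dt\theta+\partial_1\psi+\{\psi,\theta\}=0, && z=0,\\
&(q,\theta)=(q^0,\theta^0), && t=0.
\end{aligned}
\end{equation}
We work on $\Omega=\R^+\times\T$, where $\T=\R^2/\Gamma$ for a lattice $\Gamma$. The horizontal means of $q$ and $\theta$ are conserved and induce no wind, so we take them equal to zero. Then $\psi\in H^1(\Omega)$ is determined by $(q,\theta)$.

We make two assumptions. First, there are $c_0>0$ and an integer $\sigma\geq1$ such that the dual lattice $\Gamma^*$ satisfies
\begin{equation}\label{dioph}
|k_1|\geq c_0|k|^{-\sigma}\qquad\text{for all } k\in\Gamma^*\setminus\{0\}.
\end{equation}
This holds, with $\sigma=2$, for almost every rotation of any given lattice. Second, we assume that
\begin{equation}\label{compat}
q^0=\beta\theta^0\qquad\text{at } z=0 .
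\end{equation}
In other words, the total potential vorticity on the ground is $\beta$ times the total buoyancy, as it is for the steady state. This relation is preserved in time. It holds for every state obtained from the Charney flow by a horizontal displacement of the particles which is continuous up to the ground. It does not restrict $\theta^0$. Our main result is the following.

\begin{theo}\label{theo:main}
Let $\beta>0$ and let $\Gamma$ satisfy \eqref{dioph}. There exist an integer $N$ and $\eps_0>0$ with the following property. Assume that $(q^0,\theta^0)$ has zero horizontal mean, satisfies \eqref{compat}, and that
$$
\eps:=\|q^0\|_{H^N(\Omega)}+\|\theta^0\|_{H^N(\T)}\leq\eps_0 .
$$
Then \eqref{P} has a unique global classical solution with
$$(q,\theta)\in L^\infty_{\rm loc}\big([0,\infty);H^6(\Omega)\times H^6(\T)\big).$$
If the data belong to $H^m$ for every $m$, the solution is $C^\infty$.
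\end{theo}

These solutions return to equilibrium. We denote $\|f\|_*=\sup_{z\geq0}\|f(z,\cdot)\|_{C^{10}(\T)}$.

\begin{theo}\label{theo:stab}
The solution of Theorem \ref{theo:main} has the following properties.
\begin{enumerate}
\item For all $t\geq0$,
$$
\|\nabla\psi(t)\|_*+\int_t^\infty\|\bn\psi(t')\|_*\,dt'\leq\frac{C\eps}{1+t}.
$$
\item There exists $q^\infty$ such that
$$
\|q(t,z,x_1-tz,x_2)-q^\infty(z,x)\|_*\leq\frac{C\eps}{1+t}.
$$
The convergence holds also in $L^2(\Omega)$, and
$$\|q^\infty\|_{L^2(\Omega)}^2=\|q^0\|^2_{L^2(\Omega)}+\beta\|\theta^0\|_{L^2(\T)}^2 .$$
\item The rates in {\rm(1)} are optimal for every nonzero datum:
$$
\liminf_{t\to\infty}\,t\,\|\partial_z\psi(t)\|_{L^\infty}>0,\qquad \liminf_{t\to\infty}\,t^2\|\bn\psi(t)\|_{L^\infty}>0 .
$$
\end{enumerate}
\end{theo}

Thus the variance of the buoyancy on the ground is transferred entirely to the interior, where the shear mixes it. Some condition on the lattice is needed: if $\Gamma^*$ contains a nonzero vector with $k_1=0$, there are arbitrarily small steady perturbations $\psi(z,x_2)$. We do not know whether \eqref{compat} can be removed, and we do not treat $\T=\R^2$.

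The linearized problem has a long history (see Farrell \cite{Fa} and \cite{Ped}). The exchange between a surface wave and its critical layer was described by Bretherton \cite{Br}, and by Briggs, Daugherty, and Levy \cite{BDL} for plane flows. At the nonlinear level, Arnold's method gives Lyapunov stability in norms too weak to control the regularity (see Blumen \cite{Bl}). We know of no earlier nonlinear damping theorem for \eqref{QG1} \eqref{QG2}.

For the 2D Euler equation, nonlinear inviscid damping was proved by Bedrossian and Masmoudi \cite{BM}, Ionescu and Jia \cite{IJ}, and Masmoudi and Zhao \cite{MZ}, following the work of Mouhot and Villani \cite{MV} on Landau damping. We borrow from these papers the use of the profile and of time-dependent Fourier weights. They require Gevrey regularity, because of chains of echoes \cite{Be,DM}; Faou and Rousset \cite{FR} obtained Sobolev damping for a model without such chains. Here Sobolev regularity is enough, because the shear creates only vertical oscillations while the nonlinearity contains only horizontal derivatives. The difficulties are instead the small divisors and the very weak damping of the surface waves. Conditions like \eqref{dioph} have been used in magnetohydrodynamics, for instance by Liss \cite{Li}.

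When $\beta=0$ and $q=0$, the system \eqref{P} reduces to the surface quasi-geostrophic equation (SQG) of Constantin, Majda, and Tabak \cite{CMT}, with a background gradient. Then $\|\theta\|_{L^2}$ is conserved and Theorem \ref{theo:stab} fails. For that equation on the plane, Elgindi and Widmayer \cite{EW} used dispersion to extend the lifespan of small solutions. Without background gradient, special global smooth solutions were constructed in \cite{CCG,GS}; see \cite{CFG} for a recent account. The equation for $\theta$ in \eqref{P} contains the full SQG nonlinearity. Theorem \ref{theo:main} shows that its coupling with the interior prevents singularities for all small compatible data, however small $\beta>0$ may be.

\section{Reformulation of the problem}

A dilation of $(z,x)$ changes only $\beta$ and $\Gamma$, so we assume that $|k|\geq1$ for every nonzero $k\in\Gamma^*$. All wave vectors below are nonzero. We write $A\ls B$ if $A\leq CB$, with $C$ depending only on $\beta,\Gamma,c_0,\sigma$. We expand $\psi=\sum\psi_k(t,z)e^{ik\cdot x}$ and denote
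$$
K=|k|,\qquad \kappa=-k_1 .
$$
Then $q_k=\psi_k''-K^2\psi_k$, $\theta_k=\psi_k'(0)$, and \eqref{P} reads
\begin{equation}\label{modes}
\dt q_k+i\kappa zq_k-i\beta\kappa\psi_k=-\{\psi,q\}_k,\qquad \dt\theta_k-i\kappa\psi_k(0)=-\{\psi,\theta\}_k .
\end{equation}
The stream function is given by
\begin{equation}\label{green}
\psi_k(z)=-\frac{\theta_k}{K}e^{-Kz}-\frac1{2K}\int_0^\infty\big(e^{-K|z-z'|}+e^{-K(z+z')}\big)q_k(z')\,dz' .
\end{equation}
We set
$$
v_k=(q_k,\theta_k),\qquad |v_k|^2=\|q_k\|_{L^2(\R^+)}^2+\beta|\theta_k|^2,\qquad f_k=e^{i\kappa tz}q_k .
$$
By \eqref{green}, $K\|\psi_k\|_{L^\infty}\ls|v_k|$. The linear part of \eqref{modes} conserves $|v_k|$, as one integration by parts shows. It is a linear ordinary differential equation for $(f_k,\theta_k)$ in $L^\infty(\R^+)\times\C$, so its solutions are unique. We denote by $S_k(t)$ its solution operator, acting on $\psi_k$.

We separate $\psi_k$ into sheared waves and a surface wave. For $\eta\in\R$, let
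$$
\zeta=\eta-\kappa t,\qquad \xi=(\zeta,k).
$$

\begin{definition}
A representation of a function $\phi$ on $\R^+$, for the mode $k$ at the time $t$, is a pair $(\mu,c)\in L^1(\R,(1+|\eta|)d\eta)\times\C$ such that
$$
\phi(z)=-\int_\R e^{i\zeta z}\,\frac{\mu(\eta)}{|\xi|^2}\,d\eta+c\,e^{-Kz},\qquad z\geq0 .
$$
\end{definition}

Representations are not unique, and we will use this freedom. With $a=\sigma+2$, we introduce the weights
$$
w_k(\eta)=K^a+|\eta|,\qquad m_k(t,\eta)=\frac{K}{K+(|\kappa|t-|\eta|)_+}+K^{-\sigma},
$$
$$
h_k(t)=\frac1{1+t}+K^{-a},\qquad g_k(t)=-\frac{h_k'(t)}{h_k(t)}\simeq\frac{\min(1+t,K^a)}{(1+t)^2}.
$$
To a representation we associate the three quantities
\begin{align*}
P_k&=\int w_km_k|\mu|\,d\eta+K^2w_k(\kappa t)|c|,\\
D_k&=K|\kappa|\int w_k\frac{|\mu|}{|\xi|^2}\,d\eta+|\kappa|\,w_k(\kappa t)|c|,\\
G_k&=D_k+g_kP_k .
\end{align*}

\begin{theo}\label{theo:lin}
Let $(\mu^0,c^0)$ be a representation of $\phi$ at a time $t_0\geq0$. Then $S_k(t-t_0)\phi$ has a representation at every time $t\geq t_0$, which depends linearly on $(\mu^0,c^0)$ and continuously on $t$, and such that
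$$
\sup_{t\geq t_0}P_k(t)+\int_{t_0}^\infty D_k(t)\,dt\ls P_k(t_0).
$$
The constant does not depend on $k$ or $t_0$.
\end{theo}

Let us explain these weights. The sheared wave of label $\eta$ induces its largest velocity near the time $\eta/\kappa$, and little afterwards. The factor $m_k$ measures how much of this velocity is still to come, in the spirit of Glimm's interaction potential \cite{Gl}. A mode with small $\kappa$ acts for a long time. But when it meets a mode with much larger $\kappa$, the wave it creates is usually past its critical time, so that $m_k$ is small. This compensates for the small divisors.

A short surface wave decays only at the rate $\beta|\kappa|/K^2$. This is why the second term of $D_k$ lacks a factor $K$. We recover that factor from \eqref{compat}: the wave lives in a layer of thickness $1/K$, where $q$ is close to $\beta\theta$, and $\theta$ decays.

Finally, the transport term loses one derivative. The loss is harmless for $t\geq K$, since the wind decays like $t^{-2}$ on average. We therefore apply Theorem \ref{theo:lin} to the mode $k$ only from the time $K$ on, and use energy estimates before.

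\section{Properties of the representations}

\subsection{Preliminaries}
Our convention for the Fourier transform is $E(Z)=\int\widehat E(\zeta)e^{i\zeta Z}d\zeta$. We fix a real Schwartz function $E_0$ with $E_0(Z)=e^{-Z}$ for $Z\geq0$. Given a representation of $\psi_k$, we set
$$
\rho^e=\frac cK\widehat{E_0}\Big(\frac\zeta K\Big),\qquad \rho=-\frac{\mu}{|\xi|^2}+\rho^e,\qquad F=-|\xi|^2\rho .
$$
Then, for $z\geq0$,
\begin{equation}\label{dens}
\psi_k=\int e^{i\zeta z}\rho\,d\eta,\qquad q_k=\int e^{i\zeta z}F\,d\eta,\qquad f_k=\int e^{i\eta z}F\,d\eta .
\end{equation}
We also use the majorants
$$
\Phi=\frac{|c|}K\Big(1+\frac{|\zeta|}K\Big)^{-5},\qquad \rho^+=\frac{|\mu|}{|\xi|^2}+\Phi,\qquad V=\int w\rho^+d\eta .
$$
Note that $|\rho|\ls\rho^+$. We omit the index $k$ when no confusion can arise.

\begin{lemma}\label{lem:basic}
For every representation,
\begin{gather}
\int wm|\xi|^2\rho^++K\int w|\xi|\rho^+\ls P,\qquad \int w|\xi|^2\rho^+\ls K^\sigma P,\label{b1}\\
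V\ls K^\sigma D,\qquad K^2hV\ls G,\label{b2}\\
\int|\xi|\rho^+\ls\frac{K^{2\sigma}P}{1+t},\qquad \int\rho^+\ls K^{3\sigma}\Big(\frac P{(1+t)^2}+\frac D{1+t}\Big).\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
We have $w(\eta)\ls w(\kappa t)(1+|\zeta|/K)$, which controls the contribution of $\Phi$ to every integral. Moreover $K^{-\sigma}\leq m\leq2$, and $m\gtrsim K/|\xi|$ because $(|\kappa|t-|\eta|)_+\leq|\zeta|$. This gives \eqref{b1}, and in particular $K^2V\ls P$.

Next, $|\kappa|V\ls D$, so \eqref{dioph} gives $K^{2-a}V=K^{-\sigma}V\ls D$. This proves \eqref{b2} when $1+t\geq K^a$. Otherwise $K^2hV\ls P/(1+t)\ls gP$.

The bounds \eqref{b3} follow from \eqref{b1} if $t\leq1$. If $t\geq1$, we use $1\ls K^\sigma w/t$ on the set $|\eta|\geq|\kappa|t/2$, and $1\ls K^\sigma|\xi|/t$ on its complement. We conclude with \eqref{b1} and \eqref{b2}.
\end{proof}

\subsection{The nonlinear term}
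Let $n_k$ be the bounded solution of
$$
n_k''-K^2n_k=-\{\psi,q\}_k,\qquad n_k'(0)=-\{\psi,\theta\}_k .
$$
It is the source term of \eqref{modes}, written as a stream function.

\begin{prop}\label{prop:nl}
Assume that $\psi$ has finitely many modes, each given with a representation at the time $t$, and that $q=\beta\theta$ at $z=0$. If $K\leq t$, then $n_k$ has a representation such that
$$
P_k[n_k]\ls\sum_{k'+l=k,\ |l|\leq|k'|}|l|^{C_1}\big(P_l\,G_{k'}+D_l\,P_{k'}\big),
$$
where $C_1$ depends only on $\sigma$.
\end{prop}

\begin{proof}
Quantities attached to $k'$ carry a prime, and those attached to $l$ carry the index $l$. When $k=k'+l$ and $\eta=\eta'+\eta_l$, we have $\kappa=\kappa'+\kappa_l$ and $\xi=\xi'+\xi_l$. By \eqref{dens}, a representation of $n_k$ is
$$
\mu^n=\sum(k'\times l)\,\rho'*F_l,\qquad
Kc^n=i\sum(k'\times l)\iint\rho'\rho_l\Big(\frac{\zeta|\xi_l|^2}{|\xi|^2}-\zeta_l\Big)d\eta'd\eta_l,
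$$
where the sums run over all the pairs with $k'+l=k$. We average the last sum with the one in which $k'$ and $l$ are exchanged. Since $|\xi_l|^2-|\xi'|^2=2\xi\cdot\xi_l-|\xi|^2$, the expression in parentheses is replaced by
$$
\frac{\zeta\,k\cdot l-K^2\zeta_l}{|\xi|^2}=-\frac{\zeta\,k\cdot k'-K^2\zeta'}{|\xi|^2}.
$$
This cancellation is the Fourier form of the identity $\{\psi,\Delta\psi\}=\operatorname{div}\{\psi,\nabla\psi\}$, on which \cite{PV} is based. It gives
\begin{equation}\label{cn}
|c^n|\leq\sum|k'\times l|\iint|\rho'||\rho_l|\,\frac{\min(|\xi'|,|\xi_l|)}{|\xi|}.
\end{equation}

From now on we name the modes so that $|l|\leq|k'|=K'$, and $\ls_l$ allows an extra power of $|l|$ depending only on $\sigma$. We have
$$
t\geq1,\qquad K\leq2K',\qquad K'\leq2|l|K\leq2|l|t,\qquad w_k(\eta)\ls w'+|\eta_l| .
$$
Three terms have to be estimated.

\medskip\noindent{\it The surface wave.}
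Since $w_k(\kappa t)\leq w_k(\eta)+|\xi|$, we have $w_k(\kappa t)/|\xi|\leq2w_k(\eta)/K$. By \eqref{cn} and Lemma \ref{lem:basic}, the contribution of $(k',l)$ to $K^2w_k(\kappa t)|c^n|$ is
$$
\ls_l K'^2\Big(V'\int|\xi_l||\rho_l|+V_l\int|\xi'||\rho'|\Big)\ls_l\frac{K'^2V'}{t}P_l+D_lP'\ls P_lG'+D_lP' .
$$

\medskip\noindent{\it Transport by the low mode.}
We estimate $K'\iint w_km_k|\rho_l||F'|$. The numbers $(|\kappa|t-|\eta|)_+$ and $(|\kappa'|t-|\eta'|)_+$ differ by at most $|l|t+|\eta_l|$. Since also $m_k\leq2\leq2K'^\sigma m'$, we get
$$
m_k\ls_l m'\min\Big(K'^\sigma,\ 1+\frac{t+|\eta_l|}{K'}\Big),\qquad w_k\ls w'\Big(1+\frac{|\eta_l|}{K'^a}\Big).
$$
Therefore $K'w_km_k\ls_lw'm'\big(\min(K'^a,t)+|\eta_l|\big)$. By Lemma \ref{lem:basic}, the term is
$$
\ls_lP'\Big(\min(K'^a,t)\int|\rho_l|+V_l\Big)\ls_lP'(g'P_l+D_l).
$$

\medskip\noindent{\it Transport by the high mode.}
It remains to bound $|k'\times l|\int w_km_k|\rho'*F_l|$. Let
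$$
L=\min\big(|\kappa_l|t/8,\ K'^a\big),\qquad F^\flat=F_l\mathbf 1_{|\eta_l|\leq L},\qquad F^\sharp=F_l-F^\flat .
$$
By \eqref{b1}, $\int|F^\sharp|\ls_lP_l/L\ls_lh'P_l$. Moreover $\int|\rho'|\ls K'^{-a}V'\leq h'V'$. Hence the contribution of $F^\sharp$ is
$$
\ls_lK'\Big(V'\int|F^\sharp|+\int|\rho'|\int|\eta_l||F_l|\Big)\ls_lK'h'V'P_l\ls G'P_l .
$$

For $F^\flat$ we have $w_k\ls w'$. Here we use the compatibility condition: $\int F_l=q_l(0)=\beta\theta_l$, and $|\theta_l|\ls_lP_l/t$ by \eqref{b3}. Thus $|\int F^\flat|\ls_lh'P_l$. We write the contribution of the surface wave of the mode $k'$ as
$$
\rho'^e*F^\flat=\rho'^e\int F^\flat+\int\big(\rho'^e(\cdot-\eta_l)-\rho'^e\big)F^\flat(\eta_l)\,d\eta_l .
$$
The first term contributes $\ls_lK'V'h'P_l\ls G'P_l$. For the second one,
$$
|\rho'^e(\eta-\eta_l)-\rho'^e(\eta)|\ls\frac{|\eta_l|}{K'}\big(\Phi'(\eta-\eta_l)+\Phi'(\eta)\big).
$$
So what is left of $\rho'*F^\flat$ is bounded by $C\rho^**\nu$, where
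$$
\rho^*=\frac{|\mu'|}{|\xi'|^2}+\frac{\Phi'}{K'},\qquad \nu=(1+|\eta_l|)|F^\flat|\,d\eta_l+\Big(\int|\eta_l||F^\flat|\Big)\delta_0 .
$$
The measure $\nu$ is supported in $[-L,L]$ and has mass $\ls_lP_l$. We have gained a factor $K'$ on the surface wave, so that $K'|\kappa'|\int w'\rho^*\ls D'$.

We claim that, for $|\eta_l|\leq|\kappa_l|t/8$,
\begin{equation}\label{null}
|k'\times l|\,m_k(t,\eta'+\eta_l)\ls_lK'|\kappa'|+\frac{K'^2}t+\frac{K'}{t^2}\,m'|\xi'|^2 .
\end{equation}
Indeed, $|k'\times l|\leq|\kappa'||l|+K'|\kappa_l|$, which settles the case $|\kappa_l|\leq4|\kappa'|$. The part $K^{-\sigma}$ of $m_k$ is harmless, since $K^{-\sigma}\ls_l|\kappa'|$. Assume now that $|\kappa_l|>4|\kappa'|$, so that $|\kappa|\geq3|\kappa_l|/4$. If $|\eta'|\leq|\kappa_l|t/2$, then $|\kappa|t-|\eta|\geq|\kappa_l|t/8$, and we obtain the second term of \eqref{null}. If $|\eta'|>|\kappa_l|t/2$, then $m'\geq1$ and $|\xi'|\geq|\kappa_l|t/4$, and we obtain the third term by \eqref{dioph}.

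We integrate \eqref{null} against $w'\rho^*d\eta'\,d\nu$. Since $\rho^*\leq\rho'^+$ and $K'/t^2\ls_lg'$, the result is
$$
\ls_l\Big(D'+\frac{K'^2V'}t+g'P'\Big)P_l\ls G'P_l .
$$
This ends the proof.
\end{proof}

\section{Proof of the linear damping Theorem \ref{theo:lin}}

By complex conjugation we may assume $\kappa>0$. We set
$$
Z=Kz,\qquad\tau=\frac{\kappa t}K,\qquad\gamma=\frac\beta K,\qquad\varphi=K^2\psi_k,\qquad A=K^{a-1}\geq K .
$$
In this section $\eta$, $\zeta=\eta-\tau$, $\mu$ and $c$ denote the rescaled objects, so that $\varphi=-\int e^{i\zeta Z}(1+\zeta^2)^{-1}\mu\,d\eta+ce^{-Z}$. Then $m=(1+(\tau-|\eta|)_+)^{-1}+K^{-\sigma}$, and
\begin{align*}
\frac PK&=\int(A+|\eta|)m|\mu|\,d\eta+(A+\tau)|c|,\\
\frac DK\,dt&=\Big(\int\frac{(A+|\eta|)|\mu|}{1+\zeta^2}\,d\eta+\frac{A+\tau}K|c|\Big)d\tau .
\end{align*}
The linear system is
\begin{equation}\label{lin}
\partial_\tau q+iZq=i\gamma\varphi,\qquad\varphi''-\varphi=q\quad(Z>0),\qquad\partial_\tau\varphi'(0)=i\varphi(0).
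\end{equation}

We solve the first equation on the whole line. Call a Schwartz function $E$ \emph{admissible} if $E(Z)=E(0)e^{-Z}$ for $Z\geq0$. We look for
$$
\varphi=(\partial_Z^2-1)^{-1}q+\sum_{j}c_j(\tau)E_j,\qquad Z\in\R,
$$
with finitely many admissible $E_j$. On $\R^+$ this is a representation, with $\mu(\eta)=\widehat q(\eta-\tau)$ and $c=\sum E_j(0)c_j$. The group generated by $-iZ+i\gamma(\partial_Z^2-1)^{-1}$ is explicit:
$$
\widehat{U(\tau)q}(\zeta)=e^{i\gamma(\arctan\zeta-\arctan(\zeta+\tau))}\,\widehat q(\zeta+\tau).
$$
The first equation of \eqref{lin} holds if
\begin{equation}\label{duh}
q(\tau)=U(\tau-\tau_0)q(\tau_0)+i\gamma\sum_j\int_{\tau_0}^\tau c_j(\tau')U(\tau-\tau')E_j\,d\tau' .
\end{equation}
Let $\ell_0(q)$ and $\ell_1(q)$ be the value and the derivative at $Z=0$ of $(\partial_Z^2-1)^{-1}q$:
$$
\ell_0(q)=-\int\frac{\widehat q}{1+\zeta^2}\,d\zeta,\qquad\ell_1(q)=-\int\frac{i\zeta\,\widehat q}{1+\zeta^2}\,d\zeta .
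$$
A direct computation gives
\begin{equation}\label{ell}
\frac d{d\tau}\ell_1(U(\tau)q)-i\ell_0(U(\tau)q)=\ell(U(\tau)q),\qquad\ell(q)=\int\frac{2i-\gamma\zeta}{(1+\zeta^2)^2}\,\widehat q\,d\zeta .
\end{equation}
The terms of order $\zeta^{-2}$ have cancelled. Hence the kernel $\cK_E(\tau)=\ell(U(\tau)E)$ satisfies, uniformly for $0\leq\gamma\leq\beta$,
\begin{equation}\label{kern}
|\cK_E(\tau)|\leq C_E(1+\tau)^{-3},\qquad|\cK_E'(\tau)|\leq C_E(1+\tau)^{-4}.
\end{equation}
We have $\varphi(0)=\ell_0(q)+c$ and $\varphi'(0)=\ell_1(q)-c$. So the boundary condition in \eqref{lin} is the Volterra equation
\begin{equation}\label{volt}
\sum_j\Big[E_j(0)(c_j'+ic_j)-i\gamma\big(\ell_1(E_j)c_j+\cK_{E_j}*c_j\big)\Big]=s_0(\tau),
\end{equation}
where $s_0(\tau)=\ell(U(\tau-\tau_0)q(\tau_0))$ and the convolution starts at $\tau_0$.

\begin{prop}\label{prop:res}
For every $k$, there are admissible functions $E_j$, taken from a finite set independent of $k$, and a solution $(R_j)$ of \eqref{volt} with $\tau_0=0$ and $s_0=0$, such that $\sum E_j(0)R_j(0)=1$ and
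$$
\sup_{\tau\geq0}\Big(1+\frac\tau K\Big)|R_j|+\frac1K\int_0^\infty\Big(1+\frac\tau K\Big)|R_j|\,d\tau\ls1 .
$$
\end{prop}

\begin{proof}
{\it Large $K$.} We use $E_0$ alone. Let $R$ be the solution with $R(0)=1$, and set
$$
r=e^{i\tau}R,\qquad M(\tau)=\int_\tau^\infty ie^{i\tau'}\cK_{E_0}(\tau')\,d\tau',\qquad d=-i\ell_1(E_0)-M(0).
$$
An integration by parts and \eqref{kern} give $|M|\ls(1+\tau)^{-3}$. The equation for $R$ is equivalent to
$$
(r+\gamma M*r)'=-\gamma d\,r .
$$
The number $d$ is continuous in $\gamma$. At $\gamma=0$, formula \eqref{ell} gives
$$
ie^{i\tau}\cK_{E_0}(\tau)=-\frac12\int(1+|Z|)e^{-|Z|}E_0(Z)e^{i(1-Z)\tau}\,dZ .
$$
Since $E_0$ and $\ell_1(E_0)$ are real, Fourier inversion at the critical level $Z=1$ yields $\Re d=\pi e^{-2}>0$. So $\Re d\geq e^{-2}$ for small $\gamma$. Solving for $r+\gamma M*r$, we find
$$
r=e^{-\gamma d\tau}-\gamma M*r+\gamma^2d\,e^{-\gamma d\tau}*M*r .
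$$
Let $I_T=\int_0^T(1+\gamma\tau)|r|\,d\tau$. The weight is submultiplicative, so $I_T\ls\gamma^{-1}+\gamma I_T$. For small $\gamma$ this gives $I_\infty\ls\gamma^{-1}$. The same identity then gives $(1+\gamma\tau)|r|\ls1+\gamma I_\infty\ls1$.

\medskip\noindent{\it The remaining values of $K$.} There are finitely many of them, so we may fix $\gamma>0$. For $\Im\omega\geq0$, write $\widetilde u(\omega)=\int_0^\infty e^{i\omega\tau}u\,d\tau$, and define the symbol
$$
\Sigma_E(\omega)=i(1-\omega)E(0)-i\gamma\big(\ell_1(E)+\widetilde\cK_E(\omega)\big).
$$
We claim that for every such $\omega$ there is an admissible $E$ with $\Sigma_E(\omega)\neq0$.

Let us first conclude from the claim. Consider the Banach algebra of the functions $\alpha+\widetilde u$, with $\alpha\in\C$ and $\int_0^\infty(1+\tau)|u|<\infty$. Its characters are the evaluations at the points of the compact set $\{\Im\omega\geq0\}\cup\{\infty\}$. Hence finitely many elements with no common zero on this set generate the unit ideal (see \cite{GRS}). By \eqref{kern}, $\Sigma_E/(1-i\omega)$ belongs to the algebra, and its value at infinity is $E(0)$. By the claim and compactness, there are finitely many $E_j$, and elements $B_j$ of the algebra, with
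$$\sum B_j\Sigma_{E_j}/(1-i\omega)=1 .$$
Define $R_j$ by $\widetilde R_j=B_j/(1-i\omega)$. Then $(1+\tau)R_j\in L^1\cap L^\infty$ and $R_j'\in L^1$. Evaluation at infinity gives $\sum E_j(0)R_j(0)=1$. Finally, $\sum\Sigma_{E_j}\widetilde R_j=1$ is the transform of the homogeneous equation \eqref{volt}.

We now prove the claim. For an admissible $E$, let
$$
q_\omega=i\gamma\int_0^\infty e^{i\omega\tau}U(\tau)E\,d\tau,\qquad\varphi_\omega=(\partial_Z^2-1)^{-1}q_\omega+E .
$$
The function $\widehat{q_\omega}(\zeta)$ is bounded by $\gamma\|\widehat E\|_{L^1}$ and is continuous in $\omega$. So $\omega\mapsto\varphi_\omega$ is continuous from $\{\Im\omega\geq0\}$ to $H^1(\R)$. For $\Im\omega>0$ we have $(Z-\omega)q_\omega=\gamma\varphi_\omega$. Together with \eqref{ell}, this gives
\begin{equation}\label{ray}
\varphi_\omega''-\varphi_\omega-\frac{\gamma\varphi_\omega}{Z-\omega}=E''-E,\qquad\Sigma_E(\omega)=i\big(\omega\varphi_\omega'(0)+\varphi_\omega(0)\big).
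\end{equation}
For real $\omega$, the differential equation still holds away from $Z=\omega$.

Fix $\omega$ and let $L=|\omega|+1$. On $(-\infty,-L]$, the homogeneous differential equation has a solution $\varphi^*\notin L^2$. Otherwise all its solutions would be in $H^2$, and their Wronskians, being constant and integrable, would vanish. Take a smooth $\chi$, equal to $1$ on $(-\infty,-L-1]$ and to $0$ on $[-L,\infty)$. Let $E$ be the decaying solution of
$$
E''-E=\Big(\partial_Z^2-1-\frac\gamma{Z-\omega}\Big)(\chi\varphi^*).
$$
The right-hand side is smooth and supported in $[-L-1,-L]$, so $E$ is admissible.

Assume that $\Sigma_E(\omega)=0$. Set $\omega_n=\omega+i/n$, $\varphi_n=\varphi_{\omega_n}$ and $\varphi=\varphi_\omega$. By \eqref{ray}, $\omega_n\varphi_n'(0)+\varphi_n(0)\to0$, and
\begin{equation}\label{ident}
\int_0^\infty\Big(|\varphi_n'|^2+|\varphi_n|^2+\frac{\gamma|\varphi_n|^2}{Z-\omega_n}\Big)dZ=-\varphi_n'(0)\overline{\varphi_n(0)} .
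\end{equation}
If $\omega\neq0$, the right-hand side tends to $|\varphi(0)|^2/\omega$. There are four cases.
\begin{itemize}
\item If $\Im\omega>0$, the imaginary part of \eqref{ident} gives $\varphi=0$ on $\R^+$.
\item If $\omega<0$, the real part gives the same conclusion.
\item If $\omega>0$, the imaginary part gives $\pi\gamma|\varphi(\omega)|^2=0$.
\item If $\omega=0$, the equation gives $\|\varphi_n''\|_{L^1(0,1)}=O(\log n)$. Hence $\omega_n\varphi_n'(0)\to0$, and again $\varphi(\omega)=0$.
\end{itemize}
In the last two cases, $\varphi$ belongs to $H^1_0(\omega,\infty)$ and solves there an equation with a positive potential, so it vanishes on $(\omega,\infty)$. Thus $\varphi$ always vanishes for large $Z$.

This vanishing propagates to the left, even across a real singular point $Z=\omega$. Indeed, suppose that $\varphi=0$ on $(\omega,\infty)$. Then $\varphi_n(\omega)\to0$, and $|\varphi_n(Z)-\varphi_n(\omega)|\leq C|Z-\omega|^{1/2}$. So $\varphi_n/(Z-\omega_n)$ tends to the locally integrable function $\varphi/(Z-\omega)$ in the sense of distributions. Hence $\varphi$ is $C^1$ near $\omega$, and $|\varphi''(Z)|\leq C\sup_{[Z,\omega]}|\varphi'|$ to the left of $\omega$. Gronwall's lemma gives $\varphi=0$ near $\omega$.

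Therefore $\varphi=0$ on $(-L,\infty)$. Uniqueness for \eqref{ray} then gives $\varphi=\chi\varphi^*$, which is not in $L^2$. This contradiction proves the claim.
\end{proof}

We can now prove Theorem \ref{theo:lin}. Let $p_0=P(t_0)/K$. We solve \eqref{volt} by
$$
c_j(\tau)=R_j(\tau-\tau_0)c^0+\int_{\tau_0}^\tau R_j(\tau-\tau')s_0(\tau')\,d\tau' ,
$$
and define $q$ by \eqref{duh}. By \eqref{ell}, $|s_0(\tau)|\ls\int|\mu^0|(1+|\eta-\tau|)^{-3}d\eta$. Moreover
\begin{equation}\label{future}
\int_{\tau_0}^\infty\frac{d\tau}{1+(\eta-\tau)^2}\ls m(\tau_0,\eta).
\end{equation}
Since $A+\tau\leq(A+|\eta|)(1+|\eta-\tau|)$, it follows that $\int_{\tau_0}^\infty(A+\tau)|s_0|\ls p_0$. Next, $A+\tau\leq(A+\tau')(1+(\tau-\tau')/K)$ for $\tau'\leq\tau$. So Proposition \ref{prop:res} gives
$$
\sup_{\tau\geq\tau_0}(A+\tau)|c_j|+\frac1K\int_{\tau_0}^\infty(A+\tau)|c_j|\,d\tau\ls p_0 .
$$
This controls the terms of $P$ and $D$ which contain $c$. By \eqref{duh},
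$$
|\mu(\tau,\eta)|\leq|\mu^0(\eta)|+\mu^1(\eta),\qquad\mu^1(\eta)=\gamma\sum_j\int_{\tau_0}^\infty|c_j(\tau')||\widehat{E_j}(\eta-\tau')|\,d\tau' .
$$
Since $\gamma=\beta/K$, we have $\int(A+|\eta|)\mu^1\ls p_0$. The bound on $P$ follows, because $m$ is nonincreasing in time and $m\leq2$. The bound on $D$ follows from \eqref{future}. \qed

\section{Proof of the existence Theorem \ref{theo:main}}

We first keep in \eqref{modes} only the modes with $|k|\leq\Lambda$. This is an ordinary differential equation for $(f_k,\theta_k)$ in $H^6(\R^+)\times\C$. It conserves $\sum|v_k|^2$, and the derivatives in $z$ can be bounded one after the other. So its solution is global. The numbers $q_k(0)-\beta\theta_k$ solve a homogeneous linear system, so they remain zero. All the constants in $\ls$ will be independent of $\Lambda$ and of the final time $T$.

We fix an integer $s$, large in terms of $\sigma$, and set
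$$
n=s-a-3\sigma\geq71,\qquad N=2n-6,\qquad\|v\|_j^2=\sum K^{2j}|v_k|^2 .
$$
Consider a family of representations of the $\psi_k(t)$, $0\leq t\leq T$, measurable in $t$. We call \emph{size} of this family the number
$$
\sum_kK^s\Big(\sup_{[0,T]}h_kP_k+\int_0^Th_kG_k\,dt\Big).
$$
Suppose that there is a family of size $\delta$, and let $\cD(t)=\sum K^{s-a}D_k(t)$. Since $h_k\geq K^{-a}$,
\begin{equation}\label{low}
\sup_{[0,T]}\sum K^{s-a}P_k+\int_0^T\cD\,dt\leq\delta .
\end{equation}
By \eqref{dens} and Lemma \ref{lem:basic}, it follows that
\begin{gather}
\sum K^n\|\psi_k\|_{L^\infty}\ls\frac\delta{(1+t)^2}+\frac{\cD(t)}{1+t},\label{H1}\\
\sum K^n\big(\|\psi_k'\|_{L^\infty}+K\|\psi_k\|_{L^\infty}\big)\ls\frac\delta{1+t},\qquad\sum K^n\|f_k\|_{W^{1,\infty}}\ls\delta .\label{H2}
\end{gather}
The next proposition controls the mode $k$ up to the time $K$.

\begin{prop}\label{prop:high}
There is $\delta_0>0$ with the following property. If $\eps\leq1$ and there is a family of size $\delta\leq\delta_0$ on $[0,T]$, then for $t\leq T$,
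\begin{gather}
\|v(t)\|_{n-1}\ls\eps,\qquad\sum_{j\leq6}\|\partial_z^jq(t)\|_{L^2(\R^+;H^{10}(\T))}\ls\eps(1+t)^{63},\label{E1}\\
|v_k(t)|\ls\eps K^{1-N}\qquad\text{whenever } t\leq K.\label{E2}
\end{gather}
\end{prop}

\begin{proof}
Let $W_k(t)>0$ depend only on $K$ and $t$, and be nonincreasing in $t$. Set $\cE^2=\sum W_k^2|v_k|^2$. The linear terms conserve each $|v_k|$, and $\{\psi,\cdot\}$ is antisymmetric. Therefore
\begin{equation}\label{comm}
\cE\frac{d\cE}{dt}\leq\sum_{k=k'+l}|l|\,K'\,|W_k-W_{k'}|\;|\psi_lv_{k'}|\;W_k|v_k| ,
\end{equation}
where $\psi_lv_{k'}=(\psi_lq_{k'},\psi_l(0)\theta_{k'})$. In this proof $l$ is always the mode of the velocity.

For $W_k=K^j$ with $j\leq n-1$, we have $|l|K'|W_k-W_{k'}|\ls|l|^nW_{k'}$. The right-hand side of \eqref{H1} is integrable in time, so Gronwall's lemma gives $\|v\|_{n-1}\ls\eps$.

For the vertical derivatives, let $n_j=70-10j$ and
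$$
Y_j=\|\theta\|_{H^{n_j}(\T)}+\sum_{i\leq j}\|\partial_z^iq\|_{L^2(\R^+;H^{n_j}(\T))}.
$$
We know that $Y_0\ls\eps$. For $1\leq j\leq6$, the function $\partial_z^jq$ is transported, with the source
$$
j\partial_1\partial_z^{j-1}q-\beta\partial_1\partial_z^j\psi-\sum_{i=1}^j\binom ji\{\partial_z^i\psi,\partial_z^{j-i}q\},
$$
up to the truncation. By \eqref{green} and $\psi_k''=q_k+K^2\psi_k$,
\begin{equation}\label{ellip}
\|\psi_k\|_{H^i(\R^+)}\ls K^i\big(|\theta_k|+\|q_k\|_{H^{(i-2)_+}(\R^+)}\big).
\end{equation}
So the source is bounded in $L^2(\R^+;H^{n_j}(\T))$ by $C(Y_{j-1}+Y_{j-1}^2)$. The transport term is treated as above. By induction, $Y_j\ls\eps(1+t)^{2^j-1}$, which proves \eqref{E1}.

To prove \eqref{E2}, we take $W_k=W(K)$, where
$$
W(y)=y^N\big(1+(t-y)_+\big)^{-(n-3)} .
$$
This function is increasing in $y$, with $yW'(y)\ls(1+t)W(y)$.

Consider first the terms of \eqref{comm} with $|l|\leq K'$. For $y$ between $K$ and $K'$, we have $W(y)\ls|l|^{n-3}W_{k'}$ and $K'\leq2|l|y$. Hence
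$$|l|K'|W_k-W_{k'}|\ls(1+t)|l|^nW_{k'} .$$
By \eqref{H1}, these terms contribute at most $C(\delta/(1+t)+\cD)\cE^2$.

If $|l|>K'$, then $|W_k-W_{k'}|\ls K'^{\,n-3}W_l$. The integral term of \eqref{green} for the mode $l$ is bounded in $L^2$ by $C|l|^{-2}|v_l|$. The compatibility condition gives $|q_{k'}(z)|\leq\beta|\theta_{k'}|+z\|f_{k'}'\|_{L^\infty}$, which we use against the term $\theta_le^{-|l|z}/|l|$. We obtain
$$
|l|\,|\psi_lv_{k'}|\ls|v_l|\Big(|\theta_{k'}|+\frac1{|l|}\|f_{k'}\|_{W^{1,\infty}}\Big).
$$
By \eqref{H2} and Young's inequality, these terms contribute at most
$$
C\delta\,\cE\Big(\frac\cE{1+t}+\Big(\sum_l|l|^{-2}W_l^2|v_l|^2\Big)^{1/2}\Big).
$$
If $|l|\geq t/2$, then $|l|^{-1}\ls(1+t)^{-1}$. If $|l|<t/2$, then $W_l\ls|l|^{n-1}(1+t)^{-2}$, because $N=2n-6$, and we can use \eqref{E1}. Altogether,
$$
\frac{d\cE}{dt}\leq C\Big(\frac\delta{1+t}+\cD\Big)\cE+\frac{C\eps}{(1+t)^2},\qquad\cE(0)\ls\eps .
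$$
For $\delta_0$ small, this gives $\cE\ls\eps(1+t)$. Since $W_k=K^N$ when $t\leq K$, \eqref{E2} follows.
\end{proof}

Let $X(T)$ be the infimum of the sizes of all the families on $[0,T]$. The rest of the proof has three steps.

\medskip\noindent{\it Step 1: $X$ is finite and continuous.}
Fix a bounded extension operator from $H^4(\R^+)$ to $H^4(\R)$. Taking the Fourier transform of the extension of $\phi$, we obtain a representation with $c=0$, which we call \emph{standard}. It satisfies
\begin{equation}\label{std}
P_k+D_k\ls(1+t)K^{a+2}\|\phi\|_{H^4(\R^+)} .
\end{equation}
So $X$ is finite, and $X(0)\ls\eps$ for $s$ large. It is also nondecreasing.

A family on $[0,T]$ can be extended to $[0,T']$ as follows. At a time $t>T$, we represent $\psi_k(T)$ by translating $\mu(T,\cdot)$ by $\kappa(t-T)$, and we add the standard representation of $\psi_k(t)-\psi_k(T)$. There are finitely many modes, the logarithms of the weights are Lipschitz, and $t\mapsto\psi_k(t)$ is continuous in $H^4$. Hence $X(T')\leq(1+o(1))X(T)+o(1)$ as $T'-T\to0$, locally uniformly. So $X$ is continuous.

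\medskip\noindent{\it Step 2: the uniform bound.}
Given a family of size $\delta\leq\delta_0$ on $[0,T]$, we construct a new one of size at most $C(\eps+\delta^2)$.

For $t\leq K$, we use the standard representation. Interpolating between \eqref{E1} and \eqref{E2}, we get
$$
|\theta_k|+\|q_k\|_{H^2}\ls|\theta_k|+\|q_k\|_{L^2}^{2/3}\|q_k\|_{H^6}^{1/3}\ls\eps K^{22-2N/3}.
$$
By \eqref{ellip} and \eqref{std}, these times contribute to the size at most
$$
C\eps\sum_kK^{s+a+30-2N/3}.
$$
Since $N=2s-2a-6\sigma-6$, the series converges for $s$ large.

For $K<t\leq T$, we write
$$
\psi_k(t)=S_k(t-K)\psi_k(K)+\int_K^tS_k(t-t')n_k(t')\,dt' .
$$
We represent $n_k(t')$ by Proposition \ref{prop:nl}, applied to the given family. We then superpose the representations given by Theorem \ref{theo:lin}. As $h_k$ is decreasing and $h_kG_k=h_kD_k-h_k'P_k$, that theorem yields
$$
\sup_{[K,T]}h_kP_k+\int_K^Th_kG_k\,dt\ls h_k(K)P_k(K)+\int_K^Th_kP_k[n_k]\,dt .
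$$
The first term on the right has just been estimated. For the second, note that $K^sh_k\ls|l|^aK'^sh_{k'}$ when $k=k'+l$ and $|l|\leq K'$. If $s\geq C_1+2a$, Proposition \ref{prop:nl} and \eqref{low} give
$$
\sum_kK^s\int_K^Th_kP_k[n_k]\,dt\ls\sum_{k',l}K'^s|l|^{s-a}\int_0^Th_{k'}(P_lG_{k'}+D_lP_{k'})\,dt\ls\delta^2 .
$$
So $X(T)<\delta_0$ implies $X(T)\leq C(\eps+X(T)^2)$. If $\eps_0$ is small, Step 1 then gives $X(T)\ls\eps$ for every $T$. In particular, \eqref{low}, \eqref{H1}, \eqref{H2} and \eqref{E1} hold on every interval $[0,T]$, with $\delta=C\eps$.

\medskip\noindent{\it Step 3: passage to the limit.}
By \eqref{E1} and \eqref{ellip}, $(q,\theta,\psi)$ is bounded in $H^6\times H^6\times H^7$, locally in time and uniformly in $\Lambda$. The equation bounds the time derivatives locally in $z$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly, together with its first spatial derivatives, to a classical solution of \eqref{P}.

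Let $\tilde v$ be a second solution in the same class. We make the $L^2$ estimate on $v-\tilde v$, integrating first in $x$, which removes the term $z\partial_1$. Only $\{\psi-\tilde\psi,v\}$ contributes. Since $K\|\psi_k-\tilde\psi_k\|_{L^\infty}\ls|v_k-\tilde v_k|$, we find
$$
\frac d{dt}\|v-\tilde v\|_0\ls\|v\|_3\|v-\tilde v\|_0 .
$$
This proves uniqueness.

Finally, for every $j$, \eqref{comm} and $K\|\psi_k\|_{L^\infty}\ls|v_k|$ give $\frac d{dt}\|v\|_j\leq C_j\|v\|_3\|v\|_j$. So all horizontal regularity is propagated. If the data are in every $H^m$, the induction on $Y_j$, with larger indices, propagates all the vertical derivatives too. \qed

\section{Proof of the stability Theorem \ref{theo:stab}}

The bounds \eqref{H2} pass to the limit $\Lambda\to\infty$. By \eqref{low}, \eqref{H1} and Fatou's lemma,
$$
\int_t^\infty\|\bn\psi(t')\|_*\,dt'\ls\frac\eps{1+t}.
$$
This proves (1). We also have $\|\bn q\|_*\ls\eps$ by \eqref{H2}.

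The profile $f(t,z,x)=q(t,z,x_1-tz,x_2)$ satisfies
$$
\|\dt f\|_*=\|\beta\partial_1\psi+\{\psi,q\}\|_*\ls\|\bn\psi\|_* .
$$
So it converges to a limit $q^\infty$ at the rate stated in (2). To obtain the convergence in $L^2(\Omega)$, we have to show that no mass escapes to $z=\infty$. Let $\chi_H(z)$ vanish for $z\leq H$, be equal to $1$ for $z\geq2H$, and be affine in between. Then
$$
\frac d{dt}\int_\Omega\chi_Hq^2=-2\beta\int_\Omega\chi_H\Delta\psi\,\partial_1\psi=2\beta\int_\Omega\chi_H'\,\partial_z\psi\,\partial_1\psi .
$$
The right-hand side is bounded by $C\eps\|\bn\psi\|_*$, which is integrable in time. It is also bounded by $C\|\nabla\psi\|_{L^2}^2/H\ls\eps^2/H$. By dominated convergence, $\sup_t\int\chi_Hq^2\to0$ as $H\to\infty$. Hence $f(t)\to q^\infty$ in $L^2(\Omega)$. The quantity $\|q\|_{L^2}^2+\beta\|\theta\|_{L^2}^2$ is conserved and $\theta(t)\to0$, which gives the identity in (2).

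If the datum is not zero, this identity shows that $q^\infty\neq0$. Choose $k$ and $\chi\in C_c^\infty(0,\infty)$ with $\int q_k^\infty\chi\,dz\neq0$. Then
$$
\int_0^\infty e^{i\kappa tz}\chi\,(\psi_k''-K^2\psi_k)\,dz
$$
has a nonzero limit as $t\to\infty$. After one integration by parts, it is bounded by $C(t\|\psi_k'\|_{L^\infty}+\|\psi_k\|_{L^\infty})$ for $t\geq1$, and the last term tends to zero. After two, it is bounded by $Ct^2\|\psi_k\|_{L^\infty}$. This proves (3). \qed

\begin{thebibliography}{99}

\bibitem{Be} J. Bedrossian. Nonlinear echoes and Landau damping with insufficient regularity. {\em Tunis. J. Math.} 3, 2021.

\bibitem{BM} J. Bedrossian and N. Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. {\em Publ. Math. IH\'ES} 122, 2015.

\bibitem{Bl} W. Blumen. On the stability of quasi-geostrophic flow. {\em J. Atmos. Sci.} 25, 1968.

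\bibitem{BB} A. J. Bourgeois and J. T. Beale. Validity of the quasigeostrophic model for large-scale flow in the atmosphere and ocean. {\em SIAM J. Math. Anal.} 25, 1994.

\bibitem{Br} F. P. Bretherton. Critical layer instability in baroclinic flows. {\em Quart. J. Roy. Meteor. Soc.} 92, 1966.

\bibitem{BDL} R. J. Briggs, J. D. Daugherty, and R. H. Levy. Role of Landau damping in crossed-field electron beams and inviscid shear flow. {\em Phys. Fluids} 13, 1970.

\bibitem{Bu} A. P. Burger. On the non-existence of critical wavelengths in a continuous baroclinic stability problem. {\em J. Atmos. Sci.} 19, 1962.

\bibitem{CCG} \'A. Castro, D. C\'ordoba, and J. G\'omez-Serrano. Global smooth solutions for the inviscid SQG equation. {\em Mem. Amer. Math. Soc.} 266, 2020.

\bibitem{CFG} \'A. Castro, A. J. Fern\'andez, and C. Garc\'ia. Smooth nonradial stationary solutions to SQG via the half-Yamabe equation. arXiv:2608.00563, 2026.

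\bibitem{Ch} J. G. Charney. The dynamics of long waves in a baroclinic westerly current. {\em J. Meteor.} 4, 1947.

\bibitem{CS} J. G. Charney and M. E. Stern. On the stability of internal baroclinic jets in a rotating atmosphere. {\em J. Atmos. Sci.} 19, 1962.

\bibitem{CMT} P. Constantin, A. J. Majda, and E. Tabak. Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar. {\em Nonlinearity} 7, 1994.

\bibitem{DM} Y. Deng and N. Masmoudi. Long-time instability of the Couette flow in low Gevrey spaces. {\em Comm. Pure Appl. Math.} 76, 2023.

\bibitem{DG} B. Desjardins and E. Grenier. Derivation of quasi-geostrophic potential vorticity equations. {\em Adv. Differential Equations} 3, 1998.

\bibitem{EW} T. M. Elgindi and K. Widmayer. Sharp decay estimates for an anisotropic linear semigroup and applications to the surface quasi-geostrophic and inviscid Boussinesq systems. {\em SIAM J. Math. Anal.} 47, 2015.

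\bibitem{FR} E. Faou and F. Rousset. Landau damping in Sobolev spaces for the Vlasov-HMF model. {\em Arch. Ration. Mech. Anal.} 219, 2016.

\bibitem{Fa} B. F. Farrell. The initial growth of disturbances in a baroclinic flow. {\em J. Atmos. Sci.} 39, 1982.

\bibitem{GRS} I. Gelfand, D. Raikov, and G. Shilov. {\em Commutative normed rings}. Chelsea, 1964.

\bibitem{Gl} J. Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. {\em Comm. Pure Appl. Math.} 18, 1965.

\bibitem{GS} P. Gravejat and D. Smets. Smooth travelling-wave solutions to the inviscid surface quasi-geostrophic equation. {\em Int. Math. Res. Not.}, 2019.

\bibitem{IJ} A. D. Ionescu and H. Jia. Nonlinear inviscid damping near monotonic shear flows. {\em Acta Math.} 230, 2023.

\bibitem{Li} K. Liss. On the Sobolev stability threshold of 3D Couette flow in a uniform magnetic field. {\em Comm. Math. Phys.} 377, 2020.

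\bibitem{MZ} N. Masmoudi and W. Zhao. Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. {\em Ann. of Math.} 199, 2024.

\bibitem{MV} C. Mouhot and C. Villani. On Landau damping. {\em Acta Math.} 207, 2011.

\bibitem{NV} M. D. Novack and A. F. Vasseur. Global in time classical solutions to the 3D quasi-geostrophic system for large initial data. {\em Comm. Math. Phys.} 358, 2018.

\bibitem{Ped} J. Pedlosky. {\em Geophysical fluid dynamics}. Springer, second edition, 1987.

\bibitem{PV} M. Puel and A. F. Vasseur. Global weak solutions to the inviscid 3D quasi-geostrophic equation. {\em Comm. Math. Phys.} 339, 2015.

\end{thebibliography}

\end{document}
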